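\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{asmp}[lem]{Assumption}
\newtheorem{rems}[lem]{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Sq}{\mathfrak S}
\newcommand{\Tc}{T_{\mathrm c}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
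\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Rea}{Re}

\title{Microscopic Derivation of the Mei\ss ner Effect and the Berezinskii--Kosterlitz--Thouless Phase from a Short-Range BCS Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the exact Gibbs state of spin-$\frac12$ fermions on $\Z^d$, $d\ge2$, with a number-conserving pair-hopping interaction that decays exponentially over a large but fixed length. Below the Bardeen--Cooper--Schrieffer (BCS) critical temperature we prove that a weak, slowly varying magnetic field raises the free energy in proportion to the square of the transverse vector potential, uniformly in the volume and in the wave length. This is London's rigidity, and it implies the Mei\ss ner effect in linear response. In two dimensions we also bound the pair correlation function from above and from below by power laws, which establishes a Berezinskii--Kosterlitz--Thouless phase. We make no quasi-free approximation and take no mean-field limit. The Fermi surface is arbitrary and the coupling may be weak.
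\end{abstract}

\section{Introduction and Main Results}

\subsection{Introduction}

In 1933 Mei\ss ner and Ochsenfeld observed that a superconductor expels a weak magnetic field. F. and H. London \cite{LL35} traced this back to a rigidity of the electrons. Let $F(A)$ be their free energy in a divergence-free vector potential $A$ with wave vector $k$. Rigidity means that
\begin{equation}\label{London}
F(A)-F(0)\ge \rho\int|A|^2
\end{equation}
for weak fields, with a constant $\rho>0$ that is independent of the volume and stays positive as $k\to0$. In a normal metal the left side is of the order $\int|\curl A|^2$, which is smaller by a factor $|k|^2$. The bound \eqref{London} is the standard microscopic criterion for superconductivity, see \cite{SWZ93}.

Bardeen, Cooper and Schrieffer \cite{BCS57} obtained \eqref{London} within their pairing approximation. This approximation does not conserve the particle number, and its gauge invariance soon became an issue \cite{And58}. Most mathematical work takes the resulting BCS functional as its starting point \cite{HHSS08}. Ginzburg--Landau theory in a prescribed magnetic field has been derived from it in \cite{FHSS12,DHM23a,DHM23b}. Maier's thesis \cite{Mai22}, which contains the last two works, points to two larger problems: the microscopic justification of the Mei\ss ner effect, and the justification of the BCS picture from a many-body Hamiltonian.

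On the many-body level, the reduced BCS Hamiltonian is well understood, see \cite{HP26} and the references therein. Its interaction has infinite range. Thermodynamic aspects of the Mei\ss ner effect for such a model are studied in \cite{BP13}. For Kac interactions, the pressure and the equilibrium states converge to those of a mean-field model as the range tends to infinity \cite{BPR22}. This gives no information on distances that are arbitrarily large compared with the range, and these are the distances that matter in \eqref{London}. Superconducting long-range order is known for special short-range models, such as the half-filled $\pi$-flux model in $d\ge3$ \cite{Kom22} and the attractive Hubbard model on Lieb lattices \cite{GKY25}. Sewell \cite{Sew90} showed that such order, if assumed, excludes a uniform magnetic field. The renormalization group approach begun in \cite{FT91} identifies the Cooper instability but has not reached the superconducting phase.

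In two dimensions there is no long-range order at positive temperature, and pair correlations decay at least like a power \cite{KT92}. Berezinskii, Kosterlitz and Thouless \cite{Ber71,KT73} predicted a low-temperature phase in which they decay no faster than a power and \eqref{London} still holds. Fr\"ohlich and Spencer \cite{FS81} proved the existence of this phase for classical spins. We know of no published proof of a power-law lower bound, or of \eqref{London} in any dimension, for a short-range, number-conserving Hamiltonian with a Fermi surface.

In this article we prove both statements for the BCS Hamiltonian with an exponentially decaying interaction of large but fixed range, at temperatures arbitrarily close to the BCS critical temperature. The only input from BCS theory is that the BCS trial state lowers the free energy. There are two main new ingredients. The first is an exact representation of the fermionic partition function in a magnetic field, which contains a classical integer-valued flow as a factor. The second is a version of the Fr\"ohlich--Spencer theorem that allows for dependent defects of unbounded size.

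\subsection{The many-body Hamiltonian}

Let $d\ge2$ and $\Lambda:=(\Z/L\Z)^d$. We denote the fermionic annihilation operators by $c_{u\sigma}$, where $u\in\Lambda$ and $\sigma\in\{\uparrow,\downarrow\}$, and we put $b_u:=c_{u\downarrow}c_{u\uparrow}$. A \emph{bond} is an ordered pair $p=(u,v)$ of points of $\Z^d$. Two pairs are identified if they differ by a simultaneous translation in $L\Z^d$. For a function $f$ on $\Z^d$ we write $f_p:=f(u-v)$.

The hopping $h\colon\Z^d\to\R$ is even and finitely supported, and it includes the chemical potential. The interaction is
\begin{equation}\label{J}
J(z):=J^R(z)+g\,e^{-|z|},\qquad J^R(z):=\frac{\lambda\, e^{-|z|/R}}{\sum_{z'\in\Z^d}e^{-|z'|/R}},
\end{equation}
with $\lambda>0$, $R\ge1$ and $0\le g\le1$. For a smooth $L\Z^d$-periodic vector potential $A\colon\R^d\to\R^d$, let $A_p$ be its integral along the segment from $v$ to $u$. The Hamiltonian is
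\begin{equation}\label{H}
H(A):=\sum_{p}h_p\,e^{iA_p}\sum_\sigma c^*_{u\sigma}c_{v\sigma}-\sum_pJ_p\,e^{2iA_p}\,b_u^*b_v .
\end{equation}
It conserves the particle number and is gauge covariant. We write $H:=H(0)$. At temperature $T=1/\beta$ we define
\[
Z(A):=\Tr e^{-\beta H(A)},\qquad F(A):=-T\ln Z(A),\qquad G(z):=\langle b_z^*b_0\rangle ,
\]
where $\langle\cdot\rangle$ is the Gibbs state of $H$. By $\|A\|$ we denote the $L^2$-norm over one period.

\subsection{The translation-invariant BCS functional}

Let $\epsilon(k):=\sum_zh(z)e^{ik\cdot z}$ and $E_\Delta:=(\epsilon^2+\Delta^2)^{1/2}$. As a function of the gap $\Delta\ge0$, the BCS free energy per site with coupling $\lambda$ is
\[
\mathcal F_T(\Delta):=\frac{\Delta^2}\lambda+\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\Bigl[\epsilon(k)-2T\ln\Bigl(2\cosh\frac{E_\Delta(k)}{2T}\Bigr)\Bigr].
\]
Its derivative with respect to $\Delta^2$ equals
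\begin{equation}\label{gap}
\frac1\lambda-\int_{[-\pi,\pi]^d}\frac{dk}{(2\pi)^d}\,\frac{\tanh(E_\Delta(k)/2T)}{2E_\Delta(k)}
\end{equation}
and is increasing in $T$. The BCS critical temperature $\Tc$ is the supremum of the temperatures at which \eqref{gap} is negative for $\Delta=0$.

\begin{asmp}\label{A}
We assume that $\Tc>0$. This holds for every $\lambda>0$ if $\epsilon$ changes sign, that is, if there is a Fermi surface.
\end{asmp}

Given $0<T_0<\Tc$, there are therefore $\Delta_0>0$ and $e_0>0$ such that
\begin{equation}\label{e0}
\mathcal F_T(0)-\mathcal F_T(\Delta_0)\ge e_0,\qquad 0<T\le T_0 .
\end{equation}

\subsection{Main results}

Our first result is London's rigidity for the exact free energy.

\begin{bigthm}\label{T1}
Let $d\ge2$, let Assumption~\ref{A} hold and let $0<T_0<\Tc$. There are constants $c,C>0$, depending only on $d,h,\lambda,T_0$, with the following property. Suppose that $R\ge C$, $CR^{-2}\le g\le c$ and $0<T\le T_0$. Let $L$ be arbitrary and let $A(x)=\Rea(a\,e^{ik\cdot x})$, where $k\in\frac{2\pi}L\Z^d$ and $a\in\mathbb C^d$ satisfy
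\begin{equation}\label{weak}
k\cdot a=0,\qquad 0<|k|\le c/R,\qquad |a|\le c\,T^{1/2}R^{-d/2}\,|k| .
\end{equation}
Then
\begin{equation}\label{main}
cR^2\|A\|^2\le F(A)-F(0)\le CR^2\|A\|^2 .
\end{equation}
\end{bigthm}

We now let the field be generated by the sample. Let $\mathcal A_L$ be the space of divergence-free periodic fields whose wave vectors obey $0<|k|\le c/R$. Given an applied field $\varepsilon H_{\mathrm{ext}}$ and $\mu_0>0$, we consider the total free energy
\begin{equation}\label{total}
F(A)+\frac1{2\mu_0}\|\curl A-\varepsilon H_{\mathrm{ext}}\|^2,\qquad A\in\mathcal A_L .
\end{equation}

\begin{cor}[Mei\ss ner effect]\label{Meissner}
Let $R,g,T$ be as in Theorem~\ref{T1}. For small $\varepsilon$, the functional \eqref{total} has a unique critical point $A_\varepsilon$ near $0$, and it is a strict local minimum. The response field $B:=\partial_\varepsilon\curl A_\varepsilon|_{\varepsilon=0}$ satisfies
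\[
|\widehat B(k)|\le\frac{\lambda_{\mathrm L}^2|k|^2}{1+\lambda_{\mathrm L}^2|k|^2}\,|\widehat H_{\mathrm{ext}}(k)|,\qquad \lambda_{\mathrm L}:=(2c\mu_0R^2)^{-1/2}.
\]
The bound $\lambda_{\mathrm L}$ on the penetration depth does not depend on $L$.
\end{cor}

Our second result concerns pair correlations in two dimensions. Here $|z|$ is the distance from $0$ on the torus.

\begin{bigthm}\label{T2}
Let $d=2$, let Assumption~\ref{A} hold and let $0<T_0<\Tc$. There are constants $c,C>0$, and for every $R\ge C$ a constant $c_R>0$, such that
\begin{equation}\label{BKT}
c_R\,(1+|z|)^{-C/R^2}\le G(z)\le C\,(1+|z|)^{-cT/R^2}
\end{equation}
for all $0\le g\le c$, $0<T\le T_0$, $L\ge CR$ and $z\in\Lambda$.
\end{bigthm}

\begin{rems}
\begin{enumerate}[(a)]
\item The range $R$ is fixed and no constant depends on $L$. Hence \eqref{main} and \eqref{BKT} pass to the thermodynamic limit. In \eqref{main} this limit may be taken at fixed $A$, before the field or the wave vector tends to zero.

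\item By Theorem~\ref{T2}, in $d=2$ the function $G$ tends to zero but is not summable. Theorem~\ref{T1} shows that the system is rigid nevertheless. These properties characterize the Berezinskii--Kosterlitz--Thouless phase.

\item The last condition in \eqref{weak} says that the flux through a square of side $1/|k|$ is small compared with a flux quantum. Some condition of this kind is to be expected, since stronger fields create vortices. We do not treat this regime. In particular, Corollary~\ref{Meissner} concerns linear response and not the global minimizer of \eqref{total}.

\item The second term in \eqref{J} is needed only in Theorem~\ref{T1}, where it controls the paramagnetic current of single electrons. It may be as small as $CR^{-2}$. The size $R^2$ of the stiffness is due to the hopping of pairs.

\item The required range depends on $\lambda$ and $T_0$. We do not cover the Hubbard model or the local two-body potentials of \cite{Mai22}, and we make no statement for $T\ge\Tc$.
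\end{enumerate}
\end{rems}

\subsection{Organization of the paper and strategy of proof}

Section~\ref{S2} collects facts about spin reflection positivity and Gaussian measures on lattices.

In Section~\ref{S3} we expand $e^{-\beta H(A)}$ over short time windows into strictly local vertices whose traces are nonnegative. The magnetic field enters only through their complex rates. A pair hop that touches no other vertex commutes with all vertices of its window. The endpoints of such hops can therefore be rematched without changing the fermionic trace. The sum over the matchings is a permanent, which we write as a mixture of Gaussian measures on integer flows between blocks of size of order $R$.

In Section~\ref{S4} we use the BCS trial state to show that most blocks contain at least $cR^d$ such hops. It follows that the flow has a variance parameter of order $R^d$ outside a sparse set of defects.

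Section~\ref{S5} contains the Fr\"ohlich--Spencer estimate in the presence of these defects. Disordered XY models are treated in \cite{DG23,DEG26} with the help of Wells' inequality. Our defects only satisfy a Peierls bound, which does not imply domination by a product measure. We therefore build them into the multiscale expansion.

In Section~\ref{S6} we prove the main results. The phases of the flow suppress $Z(A)$ by $e^{-c\beta R^2\|A\|^2}$, while the moduli of the other rates enhance it by much less.

We denote by $c$ and $C$ positive constants whose values may differ between occurrences. They may depend on $d,h,\lambda,T_0$ but not on $R,g,T,L,A$. From Section~\ref{S43} on they may also depend on the auxiliary parameters $M_0,\delta_0,\kappa,\eta$, which are fixed by then. In Section~\ref{S5} they are absolute.

\section{Preliminaries}\label{S2}

\subsection{Spin reflection positivity}

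We use the positivity found by Lieb \cite{Lie89}. The Fock space is the tensor square of the spinless Fock space, with $c_{u\uparrow}=c_u\otimes1$ and $c_{u\downarrow}=(-1)^{\mathcal N}\otimes c_u$, where the $c_u$ are real matrices and $\mathcal N$ is the particle number. We write $X^{\otimes2}:=X\otimes X$ and $E_p:=c_u^*c_v$. Then
\[
b_u^*b_v=E_p^{\otimes2},\qquad \sum_\sigma c_{u\sigma}^*c_{v\sigma}=E_p\otimes1+1\otimes E_p .
\]
The kinetic energy at $A=0$ is $H_0=\mathfrak h\otimes1+1\otimes\mathfrak h$ with $\mathfrak h:=\sum_ph_pE_p$.

Let $\Cc$ be the closed convex cone generated by the operators $X^{\otimes2}$ with real $X$. It is closed under products, and its elements have nonnegative trace. By Trotter's formula, $e^{-t(H_0-V)}\in\Cc$ for $V\in\Cc$ and $t\ge0$. In particular, $G(z)=G(-z)\ge0$.

If $H_1,\dots,H_n$ are self-adjoint and $t_i\ge0$ add up to $\beta$, H\"older's inequality for Schatten norms gives
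\begin{equation}\label{Holder}
\bigl|\Tr[X_1e^{-t_1H_1}\cdots X_ne^{-t_nH_n}]\bigr|\le\prod_i\|X_i\|\,(\Tr e^{-\beta H_i})^{t_i/\beta}.
\end{equation}
The free energy $\mathsf F(X):=-T\ln\Tr e^{-\beta X}$ is concave in $X$ and $1$-Lipschitz in the operator norm. It is additive for even operators on disjoint sets of sites.

\subsection{Gaussian measures on lattices}

For a discrete subgroup $\Lb$ of $\R^N$ and a positive definite quadratic form $\Dc$ we put
\[
\Theta(v,\xi):=\sum_{n\in\Lb+v}e^{-\Dc(n)/2+i\langle n,\xi\rangle},\qquad\Theta(v):=\Theta(v,0).
\]
The next lemma and its proof are variants of those of Regev and Stephens-Davidowitz \cite{RS17}.

\begin{lem}\label{RSD}
Let $\Theta'$ be defined with a subgroup $\Lb'\subseteq\Lb$ and a form $\Dc'\ge\Dc$. For all $v,w,\xi\in\R^N$ we have
\[
|\Theta(v,\xi)|\le\Theta(v)\,\frac{\Theta'(0,\xi)}{\Theta'(0)},\qquad
\Theta(v+w)+\Theta(v-w)\ge2\,\Theta(v)\,\frac{\Theta'(w)}{\Theta'(0)} .
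\]
\end{lem}

\begin{proof}
Suppose first that $\Theta'=\Theta$. For $s\in\Lb/2\Lb$ let $\vartheta_s(v,\xi):=\sum_{n\in2\Lb+s+v}e^{-\Dc(n)/4+i\langle n,\xi\rangle/2}$. Passing to the sum and the difference of the summation variables, we find
\[
\Theta(v,\xi)\,\Theta(v',\xi')=\sum_s\vartheta_s(v+v',\xi+\xi')\,\vartheta_s(v-v',\xi-\xi').
\]
Thus $\Theta(v,\xi)\Theta(0)=\sum_s\vartheta_s(v,\xi)^2$ and $\Theta(v)\Theta(0,\xi)=\sum_s|\vartheta_s(v,\xi)|^2$, which gives the first bound. The second follows from
\[
2\Theta(v)\Theta(w)\le\sum_s\bigl[\vartheta_s(v+w,0)^2+\vartheta_s(v-w,0)^2\bigr]=\Theta(0)\bigl[\Theta(v+w)+\Theta(v-w)\bigr].
\]
In general, $e^{-\Dc/2}$ is the convolution of $e^{-\Dc'/2}$ with a positive Gaussian measure, and $\Lb$ is a union of cosets of $\Lb'$. We apply the bounds for $\Theta'$ to each term of this decomposition.
\end{proof}

\section{A Representation Formula for the Partition Function}\label{S3}

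\subsection{Blocks, windows and vertices}

Let $M_0\ge2$ be large and let $0<\delta_0\le1/T_0$ be small. Both will be fixed in Section~\ref{S42}. We may assume that $m:=\lfloor L/(M_0R)\rfloor$ is large. We put $M:=L/m\in[M_0R,2M_0R]$ and $[u]:=\lfloor u/M\rfloor\in\Z^d$. This divides $\Lambda$ into \emph{blocks} $Q_x$, indexed by $x\in\T:=(\Z/m\Z)^d$. We also divide $[0,\beta]$ into \emph{windows} of equal length $\delta\in[\delta_0/2,\delta_0]$.

Let $U_\tau:=\exp\bigl(\tau(h\otimes1-1\otimes h)\bigr)$, where $h$ acts by convolution on one endpoint of a bond. This is a real symmetric kernel with $e^{\tau\mathfrak h}E_se^{-\tau\mathfrak h}=\sum_pU_\tau(p,s)E_p$. We put
\[
\mu_\tau(p,s):=2U_\tau(p,s)^2-|U_\tau(p,s)|\sum_{p'}|U_\tau(p',s)| .
\]
Let $|p-s|$ be the sum of the distances between corresponding endpoints, minimized over representatives. Since $h$ has finite range, the exponential series gives for $0\le\tau\le\delta$
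\begin{equation}\label{U}
\sum_s\bigl(|U_\tau(p,s)-1_{p=s}|+|\mu_\tau(p,s)-1_{p=s}|\bigr)e^{2|p-s|}\le C\delta .
\end{equation}
We also have $J_s\le e^{|p-s|}J_p$. Multiplying out shows that
\begin{equation}\label{square}
\Bigl(\sum_pU_\tau(p,s)E_p\Bigr)^{\otimes2}=\sum_{\{p,p'\}}|U_\tau(p,s)U_\tau(p',s)|\,(E_p\pm E_{p'})^{\otimes2}+\sum_p\mu_\tau(p,s)E_p^{\otimes2}.
\end{equation}
The first sum runs over unordered pairs of distinct bonds, and $\pm$ is the sign of $U_\tau(p,s)U_\tau(p',s)$.

Let $\kappa:=e^{-2M_0}/(2d)$ and let $\eta>0$ be small. We abbreviate
\[
\nu_p:=\frac g{16}\,e^{-|u-v|},\qquad \varphi_p:=\sum_sU_\tau(p,s)\,h_s\,(1-e^{iA_s}).
\]
A \emph{vertex} consists of a time $\tau\in[0,\delta]$ and a label of one of the following four kinds. Each vertex has an operator $O\in\Cc$ and a complex rate $w(A)$.
\begin{enumerate}[(a)]
\item A \emph{mixed} vertex $(s,\{p,p'\})$ has the operator $(E_p\pm E_{p'})^{\otimes2}$ from \eqref{square}. Its rate is $|U_\tau(p,s)U_\tau(p',s)|\,J_s\,e^{2iA_s}$.
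\item A \emph{shift} vertex $(p,\pm)$ has the operator $(1\pm E_p)^{\otimes2}$ and the rate $\nu_p\pm\varphi_p/2$.
\item A \emph{carrier} $(p,\gamma)$ consists of a bond with $u\ne v$ in $\Lambda$ and a nearest-neighbor walk $\gamma$ in $\Z^d$ from $[v]$ to $[u]$, of length $|\gamma|\ge0$. Its operator is $E_p^{\otimes2}$ and its rate is $\eta R^{-d}\kappa^{|\gamma|}e^{2iA_{p,\gamma}}$. Here $A_{p,\gamma}$ is the integral of $A$ along the polygon $v,M\gamma_0,\dots,M\gamma_{|\gamma|},u$.
\item A \emph{plain} vertex $p$ has the operator $E_p^{\otimes2}$. Its rate is $\sum_s\mu_\tau(p,s)J_se^{2iA_s}-2\nu_p$ minus the sum of the rates of all carriers on $p$.
\end{enumerate}
Carriers and plain vertices are called \emph{hops}. The \emph{support} of a vertex is the set of endpoints of $p$ in $\Lambda$, together with those of $p'$ in case (a). Vertices with disjoint supports have commuting operators. The shift vertices are a discrete form of the Gaussian domination of Kubo and Kishi \cite{KK90}.

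We have $J^R_p\ge cR^{-d}e^{-|u-v|/R}$ and $|u-v|\le2M_0R\,(|[u]-[v]|_1+d)$. We can therefore fix $\eta$, depending on $M_0$, such that the total rate of the carriers on $p$ at $A=0$ obeys
\begin{equation}\label{wc}
w_p^{\mathrm c}\le2\eta R^{-d}e^{-2M_0|[u]-[v]|_1}\le J^R_p/4 .
\end{equation}
For small $\delta_0$, \eqref{U} shows that the total rate $w_p^{\mathrm h}$ of the hops on $p$ at $A=0$ lies between $3J_p/4$ and $2J_p$. Thus all rates $w(0)$ are nonnegative, and plain vertices have $w(0)\ge J_p/2$. Moreover,
\begin{equation}\label{rate}
\text{the rates $w(0)$ of all labels whose support contains a given site add up to at most $C$.}
\end{equation}

By \eqref{square}, the sum of $w(A)O$ over all labels equals $e^{\tau H_0}(H_0-H(A))e^{-\tau H_0}+2\sum_p\nu_p$. We subtract the constant $2\sum_p\nu_p$ from $H(A)$, which affects none of our statements. The Dyson series then reads
\begin{equation}\label{Dyson}
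e^{-\delta H(A)}=e^{-\delta H_0}\int d\omega\;w(\omega,A)\,O(\omega).
\end{equation}
The integral runs over finite sets $\omega$ of vertices, $w(\omega,A)$ is the product of their rates, and $O(\omega)$ is the time-ordered product of their operators.

We insert \eqref{Dyson} for every window into $Z(A)$. All resulting traces are nonnegative and independent of $A$. For $A=0$, division by $Z(0)$ gives a probability measure $\Pp$ on the configurations of all windows. Each single window has the law
\[
Z(0)^{-1}\,w(\omega,0)\Tr\bigl[e^{-(\beta-\delta)H}e^{-\delta H_0}O(\omega)\bigr]\,d\omega .
\]

\begin{lem}\label{Ruelle}
Under $\Pp$, the correlation function (factorial moment density) of any $n$ vertices is at most $C^n$ times the product of their rates $w(0)$.
\end{lem}

\begin{proof}
Summing over all other vertices restores the semigroup $e^{-tH}$ between the given ones. Their operators become $e^{-\tau H_0}Oe^{\tau H_0}$, which have norm at most $C$. Now apply \eqref{Holder}.
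\end{proof}

\subsection{Isolated carriers}

A hop is \emph{isolated} if its support is disjoint from those of all other vertices in its window. Let $X$ and $Y$ be the sets of the sites $u$ and $v$, respectively, of the isolated carriers in a window, and let $\omega'$ consist of the remaining vertices. We call $(\omega',X,Y)$ the \emph{skeleton} of $\omega$. The operator
\[
O(\omega)=O(\omega')\prod_{u\in X}b_u^*\prod_{v\in Y}b_v
\]
depends only on the skeleton. The configurations with a given skeleton arise by choosing a bijection from $Y$ to $X$ and, for each resulting pair of sites, an arbitrary time, bond and walk.

For an oriented edge of $\T$ from $y$ to $x$ let $\xi(y,x):=2\int_{My}^{Mx}A$. Let $\mathsf A_A$ be the adjacency matrix of $\T$ with entries $\mathsf A_A(x,y)=e^{i\xi(y,x)}$, and put $\mathsf C_A:=(1-\kappa\mathsf A_A)^{-1}$. The total rate of the carriers from a site $v$ to a site $u$ is
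\[
\eta R^{-d}e^{i(\chi_u-\chi_v)}\,\mathsf C_A([u],[v]),\qquad \chi_u:=2\int_{M[u]}^uA .
\]
Up to a phase, the isolated carriers thus contribute $(\delta\eta R^{-d})^{|X|}$ times the permanent
\[
\Pi_A(N^+,N^-):=\per\bigl(\mathsf C_A([u],[v])\bigr)_{u\in X,\,v\in Y}.
\]
It depends only on the numbers $N_x^+:=|X\cap Q_x|$ and $N_x^-:=|Y\cap Q_x|$, and $\Pi_0>0$.

\begin{prop}[Representation formula]\label{Rep}
For $g>0$ we have
\begin{equation}\label{RepZ}
\frac{Z(A)}{Z(0)}\le\E\Bigl[\prod_{\mathrm{vertices}}\frac{|w(A)|}{w(0)}\prod_{\mathrm{windows}}\frac{|\Pi_A(N^+,N^-)|}{\Pi_0(N^+,N^-)}\Bigr].
\end{equation}
For $g\ge0$, any window and $x,y\in\T$ we have
\begin{equation}\label{RepG}
\E\Bigl[N_x^+N_y^-\,\frac{\Pi_0(N^+-1_x,N^--1_y)}{\Pi_0(N^+,N^-)}\Bigr]\le\delta\eta R^{-d}\sum_{u\in Q_x,\,v\in Q_y}G(u-v).
\end{equation}
\end{prop}

\begin{proof}
For \eqref{RepZ} we sum over the isolated carriers at fixed skeletons and then take absolute values. Carriers have $|w(A)|=w(0)$, so they may be included in the first product.

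For \eqref{RepG} we write $N_x^+N_y^-$ as a sum over $u\in X\cap Q_x$ and $v\in Y\cap Q_y$. The denominator cancels the permanent in the weight of the skeleton. For given $u\ne v$, what remains is $\delta\eta R^{-d}$ times
\[
Z(0)^{-1}\int d\omega\;w(\omega,0)\Tr\bigl[e^{-(\beta-\delta)H}e^{-\delta H_0}O(\omega)\,b_u^*b_v\bigr],
\]
restricted to those $\omega$ in which no support contains $u$ or $v$. The integrand is nonnegative, and the unrestricted integral is $G(u-v)$.
\end{proof}

\subsection{Integer flows}

By Wick's theorem, $\Pi_A$ is a moment of a complex Gaussian field $\Phi$ on $\T$:
\[
\Pi_A(N^+,N^-)=\det(1-\kappa\mathsf A_A)\int\prod_x\frac{d^2\Phi_x}\pi\;\Phi_x^{N_x^+}\,\overline{\Phi_x}^{\,N_x^-}\;e^{-\langle\Phi,(1-\kappa\mathsf A_A)\Phi\rangle}.
\]
We write $\Phi_x=r_xe^{i\theta_x}$, expand $e^{s\cos\theta}=\sum_nI_n(s)e^{in\theta}$ on each edge, and integrate over the angles. This gives
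\begin{equation}\label{flow}
\frac{\Pi_A(N^+,N^-)}{\det(1-\kappa\mathsf A_A)}=\int\prod_x2r_x^{N_x^++N_x^-+1}e^{-r_x^2}\,dr_x\sum_ne^{i\langle n,\xi\rangle}\prod_{e=\{x,y\}}I_{n_e}(2\kappa r_xr_y).
\end{equation}
The sum runs over the integer flows $n$ on $\T$ with net inflow $N_x^+-N_x^-$ at each $x$. These form a coset $\Lb+n_*$ of the lattice $\Lb$ of divergence-free integer flows.

By a theorem of Hartman and Watson \cite{HW74}, for each $s>0$ there is a probability measure $\varpi_s$ on $(0,\infty)$ such that
\begin{equation}\label{HW}
I_n(s)=I_0(s)\int e^{-tn^2/2}\,\varpi_s(dt),\qquad n\in\Z .
\end{equation}
See \cite{DF22} for the resulting relation between the XY and Villain models. We insert \eqref{HW} on every edge. The sum over $n$ in \eqref{flow} becomes $\Theta_t(n_*,\xi)$, where $\Theta_t$ is defined with $\Lb$ and $\Dc_t(n):=\sum_et_en_e^2$.

We enlarge the probability space of a window by the variables $(r,t)$. Given $\omega$, their law is the normalized integrand at $A=0$. Then
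\begin{align}
\frac{\Pi_A(N^+,N^-)}{\Pi_0(N^+,N^-)}&=\frac{\det(1-\kappa\mathsf A_A)}{\det(1-\kappa\mathsf A_0)}\;\E\Bigl[\frac{\Theta_t(n_*,\xi)}{\Theta_t(n_*)}\,\Big|\,\omega\Bigr],\label{PiA}\\
\frac{\Pi_0(N^+-1_x,N^--1_y)}{\Pi_0(N^+,N^-)}&=\E\Bigl[\frac1{r_xr_y}\,\frac{\Theta_t(n_*+n_{xy})}{\Theta_t(n_*)}\,\Big|\,\omega\Bigr].\label{Pixy}
\end{align}
In \eqref{Pixy} we assume $N_x^+,N_y^-\ge1$, and $n_{xy}$ is any integer unit flow from $x$ to $y$.

\section{Trial States and A Priori Bounds}\label{S4}

Throughout this section we consider a single window at $A=0$. Given a set $\mathcal X\subseteq\T$ of blocks, let $\Omega$ be their union. A bond is \emph{internal} if $u\ne v$, $[u]=[v]$, and this block belongs to $\mathcal X$. We put $V_{\mathcal X}:=\sum_{p\text{ internal}}J_p^R\,b_u^*b_v$.

\subsection{The BCS trial state}

\begin{lem}\label{trial}
We have $\mathsf F(H+V_{\mathcal X})-\mathsf F(H)\ge|\Omega|\,\bigl[e_0-C(M_0^{-1}+g+R^{-d})\bigr]$.
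\end{lem}

\begin{proof}
From both operators we delete all terms that touch a block of $\mathcal X$ without lying inside it. Inside these blocks we also delete the interaction terms proportional to $g$ and those with $u=v$. Since $\sum_z(J(z)+|h(z)|)|z|\le CR$, the error has the stated size. It remains to bound $\mathsf F(H_{0,Q})-\mathsf F(H_{0,Q}-V_Q)$ for a single block $Q$. Here the kinetic energy $H_{0,Q}$ may be given periodic boundary conditions, at a further cost $C|Q|/M$.

Let $\varrho$ be the Gibbs state of $H_\Delta:=H_{0,Q}-\Delta\sum_{u\in Q}(b_u+b_u^*)$ at $\Delta=\Delta_0$. It is translation invariant, and $\alpha_0:=\varrho(b_u)$ is real. Wick's theorem gives $\varrho(b_u^*b_v)=\alpha_0^2+\varrho(c^*_{u\uparrow}c_{v\uparrow})^2\ge\alpha_0^2$. By the Gibbs variational principle,
\[
\mathsf F(H_{0,Q}-V_Q)\le\mathsf F(H_{\Delta_0})+|Q|\bigl(2\Delta_0\alpha_0-\lambda\alpha_0^2+CM_0^{-1}\bigr),
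\]
and $2\Delta_0\alpha_0-\lambda\alpha_0^2\le\Delta_0^2/\lambda$. Finally, $|Q|^{-1}\mathsf F(H_\Delta)+\Delta^2/\lambda$ is a Riemann sum for $\mathcal F_T(\Delta)$ with error at most $C/M$. The claim follows from \eqref{e0}.
\end{proof}

\subsection{The number of isolated carriers}\label{S42}

\begin{prop}\label{many}
The parameters $M_0$ and $\delta_0$ can be fixed such that the following holds for small $g$ and large $R$. With $N_0:=cR^d$ we have, for every $\mathcal X\subseteq\T$,
\[
\Pp\bigl(\min\{N_x^+,N_x^-\}\le N_0\text{ for all }x\in\mathcal X\bigr)\le e^{-N_0|\mathcal X|}.
\]
\end{prop}

\begin{proof}
To a hop on an internal bond $p$ we assign the factor $1-J_p^R/(4w_p^{\mathrm h})\in[\frac23,1]$. Let $\Xi$ be the product of these factors over all such hops, and let $\Xi_{\mathrm{iso}}$ be the product over the isolated ones. In Steps 1 and 2 the constants $C$ do not depend on $M_0,\delta_0,\kappa,\eta$.

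\emph{Step 1.} The factor $\Xi$ lowers the rate of each internal hop by $J_p^R/4$. Hence $\E\,\Xi=Z(0)^{-1}\Tr[e^{-(\beta-\delta)H}\Gamma(\delta)]$, where $\Gamma(0)=1$ and
\[
\Gamma'(\tau)=-\bigl(H+\tfrac14e^{-\tau H_0}V_{\mathcal X}e^{\tau H_0}\bigr)\Gamma(\tau).
\]
The operator in brackets differs from $H+V_{\mathcal X}/4$ by at most $C\delta|\Omega|$ in norm. We expand in this difference and use \eqref{Holder}, the concavity of $\mathsf F$ and Lemma~\ref{trial}. This yields
\begin{align*}
\E\,\Xi&\le\exp\bigl(-\delta\,[\mathsf F(H+V_{\mathcal X}/4)-\mathsf F(H)]+C\delta^2|\Omega|\bigr)\\
&\le\exp\bigl(-\delta|\Omega|\,[e_0/4-C(M_0^{-1}+g+R^{-d}+\delta)]\bigr).
\end{align*}

\emph{Step 2.} We join two vertices if their supports intersect. Let $N'$ be the total size of those connected components that have at least two vertices and touch $\Omega$. Then $\Xi_{\mathrm{iso}}\le2^{N'}\Xi$. We bound $2^{N'}$ by the sum of $\prod_i2^{|K_i|}$ over all families of disjoint connected subsets $K_i\subseteq\omega$ that touch $\Omega$ and have $|K_i|\ge2$. Lemma~\ref{Ruelle}, \eqref{rate} and Cayley's count of rooted spanning trees give
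\[
\E\,2^{N'}\le\exp\Bigl(|\Omega|\sum_{j\ge2}\frac{j^{j-1}}{j!}(C\delta)^j\Bigr)\le e^{C\delta^2|\Omega|}.
\]
We now fix $M_0$ large and $\delta_0$ small. For small $g$ and large $R$ we obtain $\E\,\Xi\cdot\E\,2^{N'}\le e^{-\delta e_0|\Omega|/8}$.

\emph{Step 3.} Let $N''$ be the number of isolated carriers on internal bonds. All hops on $p$ have the same operator and support. If we forget which hops are carriers and condition on the rest, each hop is therefore a carrier independently with probability $w_p^{\mathrm c}/w_p^{\mathrm h}$. On internal bonds we have $w_p^{\mathrm c}\ge\eta R^{-d}\ge sJ_p^R$ with a constant $0<s\le\frac14$. Since $1-x\ge e^{-2x}$ for $0\le x\le\frac12$, we find
\[
\E\,e^{-N''}\le\E\prod e^{-w_p^{\mathrm c}/(2w_p^{\mathrm h})}\le\E\,\Xi_{\mathrm{iso}}^s\le\bigl(\E\,\Xi\cdot\E\,2^{N'}\bigr)^s\le e^{-2N_0|\mathcal X|}.
\]
The product runs over the isolated internal hops. The third step is H\"older's inequality, and the last one holds with $N_0=cR^d$. Since $N''\le\sum_{x\in\mathcal X}\min\{N_x^+,N_x^-\}$, Markov's inequality proves the claim.
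\end{proof}

\subsection{Sparsity of the defects}\label{S43}

Given $\Upsilon\ge1$, we call an edge $e$ of $\T$ \emph{bad} if $t_e>1/\Upsilon$. A plaquette is \emph{bad} if one of its edges is bad.

\begin{prop}\label{Peierls}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that the following holds for $\Upsilon:=c_\varepsilon R^d$, small $g$ and large $R$. Any $n$ given parallel plaquettes are all bad with probability at most $\varepsilon^n$.
\end{prop}

\begin{proof}
At $A=0$, the sum over flows in \eqref{flow} is increasing in each $r_x$. Given $\omega$ and all other moduli, $r_x^2$ therefore dominates a Gamma variable with shape $s=1+(N_x^++N_x^-)/2$. Such a variable is at most $s/8$ with probability at most $(e^{7/8}/8)^s\le2^{-s}$.

Next, $\Theta_t(n_*)$ is decreasing in each $t_e$. Given $\omega$, $r$ and all other $t_{e'}$, the law of $t_e$ is therefore dominated by $\varpi_s$ with $s=2\kappa r_xr_y$. By \eqref{HW} with $n=1$,
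\[
\varpi_s(t>1/\Upsilon)\le\frac{1-I_1(s)/I_0(s)}{1-e^{-1/(2\Upsilon)}}\le\frac{C\Upsilon}s .
\]
A bad plaquette has a witness of one of three kinds:
\begin{enumerate}[(i)]
\item a corner with $\min\{N_x^+,N_x^-\}\le N_0$;
\item a corner with $\min\{N_x^+,N_x^-\}>N_0$ and $r_x^2\le N_0/8$;
\item a bad edge with $r_x^2>N_0/8$ at both ends.
\end{enumerate}
By Proposition~\ref{many} and the two conditional bounds, $j$ given distinct corners or edges are witnesses of one given kind with probability at most $\varepsilon_1^j$. Here $\varepsilon_1:=\max\{2^{-N_0},C\Upsilon/N_0\}$.

Among our $n$ plaquettes we choose $n'\ge n/9$ without common corners. There are $12^{n'}$ ways to assign witnesses to them, and in each case at least $n'/3$ are of the same kind. The probability in question is thus at most $(12\varepsilon_1^{1/3})^{n'}$. It remains to take $c_\varepsilon$ small and $R$ large.
\end{proof}

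\section{The Fr\"ohlich--Spencer Estimate in the Presence of Holes}\label{S5}

In this section $\Sq:=\{1,\dots,m_1-1\}^2\subseteq\Z^2$ with $m_1$ large, and $\Bc\subseteq\Sq$. In the application, $\Sq$ is the set of plaquettes of a planar square in $\T$ with $m_1^2$ sites, and $\Bc$ is the set of the bad ones. Distances refer to the maximum norm, and $B(x,r)$ is the closed ball. We use the scales
\[
\ell_j:=\ell_0^{(3/2)^j},\qquad\ell_j':=\ell_j^{5/4},
\]
where $\ell_0$ is a large absolute constant, and we put $\ell'_{-1}:=0$.

\subsection{Islands and holes}

We decompose $\Bc$ by G\'acs' method, see \cite{DRS12}. Let $\Bc_0:=\Bc$. An \emph{island of level $j$} is a nonempty set $I\subseteq\Bc_j$ of diameter at most $10\ell_j$ with $\dist(I,\Bc_j\setminus I)>\ell_{j+1}$. Removing all islands of level $j$ from $\Bc_j$ gives $\Bc_{j+1}$. The islands of all levels partition $\Bc$.

Let $\mathcal H_\infty$ be the union of $\Sq^{\mathrm c}$ and, for every $j$, of those islands of level $j$ whose distance from $\Sq^{\mathrm c}$ is at most $\ell_{j+1}$. We call $\mathcal H_\infty$ the \emph{hole of level $\infty$}. The other islands are the \emph{holes} of finite level. A hole of finite level $j$ has distance more than $\ell_{j+1}$ from the other holes of level $j$. It has distance more than $\ell_{j+1}/2$ from all holes of higher level, because an island of level less than $j$ in $\mathcal H_\infty$ lies within $2\ell_j$ of $\Sq^{\mathrm c}$. Two neighboring points of $\Bc\cup\Sq^{\mathrm c}$ lie in the same hole.

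We choose a base point in each hole of finite level. For $z$ in such a hole, let $\hat z$ be its base point. For $z\in\mathcal H_\infty$ let $\hat z$ be a closest point of $\Sq^{\mathrm c}$, and otherwise let $\hat z:=z$. We put $D(z):=|z-\hat z|$.

\begin{lem}\label{Gacs}
Let $\Bc^1,\dots,\Bc^N$ be random subsets of $\Sq$ with $\Pp(F_i\subseteq\Bc^i\text{ for all }i)\le\varepsilon^{\sum_i|F_i|}$ for all sets $F_i$. Then $\E\prod_iD^i(z_i)^4\le(\varepsilon')^N$ for all points $z_i$. Here $\varepsilon'$ depends only on $\varepsilon$ and tends to zero with it.
\end{lem}

\begin{proof}
If $z\in\Bc_{j+1}$, then $\Bc_j\cap B(z,5\ell_j)$ is not an island of level $j$. Hence there is $z'\in\Bc_j$ with $5\ell_j<|z-z'|\le5\ell_j+\ell_{j+1}$. By induction, $z\in\Bc_j$ implies that $\Bc$ contains one of at most $n_j$ deterministic sets of $2^j$ points in $B(z,2\ell_j)$. Here $n_0=1$ and $n_{j+1}\le(5\ell_{j+1})^2n_j^2$, so that $n_j\le C^{2^j}$. On an island of level $j$ we have $D\le2\ell_{j+1}$. The claim thus holds with $\varepsilon':=\sum_j(2\ell_{j+1})^4(C\varepsilon)^{2^j}$.
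\end{proof}

\subsection{The multiscale expansion}

Let $\Wc$ be the space of real functions on $\Z^2$ that are constant on each hole and vanish on $\mathcal H_\infty$. Let $\Wc_\Z$ consist of the integer-valued ones. We put
\[
\Dc(\sigma):=\frac1\Upsilon\sum_e(\nabla_e\sigma)^2,\qquad\Theta(\sigma):=\sum_{\psi\in\Wc_\Z}e^{-\Dc(\psi+\sigma)/2},
\]
where $e$ runs over the edges of $\Z^2$.

\begin{prop}\label{FS}
If $\Upsilon$ is large, then for every set $\Bc$ and every $\sigma\in\Wc$ we have
\[
\Theta(\sigma)\ge\Theta(0)\exp\Bigl(-\frac1{4\Upsilon}\sum_e\dist(\nabla_e\sigma,\Z)^2\Bigr).
\]
\end{prop}

For $\Bc=\emptyset$ this is the estimate behind \cite{FS81}, see also \cite{KP17}. Our proof follows their expansion into charge densities, with rapidly growing scales as in \cite{MKP90}. The new point is the treatment of the holes. A hole first absorbs the charges near it, and it enters the expansion only at its own scale. We begin with the construction of the spin waves.

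\begin{lem}\label{cap}
For each $i<j$ let two families of subsets of $\Z^2$, called obstacles, be given. Suppose that they have diameter at most $2\ell_i'$ and that two members of the same family have distance at least $\ell_{i+1}$. Let $x\in\Z^2$, $r\ge\max\{1,10\ell'_{j-1}\}$ and $r'\ge9r$. Then there is a function $\zeta\colon\Z^2\to[0,1]$ that is constant on every obstacle, equals $1$ on $B(x,r/2)$, vanishes outside $B(x,r')$, and satisfies $\Dc(\zeta)\le C/(\Upsilon\ln(r'/r))$.
\end{lem}

\begin{proof}
Let $d_*$ be the graph distance in which jumps inside an obstacle are free. We claim that $|x-y|\le2d_*(x,y)+10\ell_{j-1}'$.

We add the families one at a time, in the order of their levels. Suppose that $|x-y|\le a_1d_*(x,y)+a_2$ holds before a family with diameter $\Delta$ and separation $S$ is added. An optimal path jumps at most once inside each new obstacle. If it makes $n$ such jumps, it consists of $n+1$ other pieces. The sum $\Sigma$ of the distances between their endpoints satisfies
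\[
(n-1)S\le\Sigma\le a_1d_*(x,y)+(n+1)a_2,\qquad|x-y|\le\Sigma+n\Delta .
\]
The bound therefore persists with $(sa_1,\,2sa_2+\Delta)$ in place of $(a_1,a_2)$, where $s=(1+\Delta/S)/(1-a_2/S)$. We start from $(1,0)$. By induction, $a_2\le10\ell_i'$ and $s\le1+C\ell_i^{-1/4}$ on level $i$. The claim follows for large $\ell_0$.

Let $\zeta:=f(d_*(x,\cdot))$, where $f=1$ on $[0,r]$, $f=0$ on $[r'/3,\infty)$, and $f$ is affine in the logarithm in between. By the claim, $\zeta$ vanishes outside $B(x,r')$, and its gradient at $y$ is at most $C/((r+|y-x|)\ln(r'/r))$. Summing the squares gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{FS}]
\emph{Step 1: Notation.} For a finitely supported $\rho\colon\Z^2\to\Z$ let $\mathsf c_\rho:=\cos(2\pi\langle\rho,\cdot\rangle)$. The \emph{comb} at $y$ is the formal Fourier series $1+2\sum_{q\ge1}\mathsf c_{q1_y}$. Consider the product of the combs at all base points and at all sites outside the holes. By Poisson summation, $\Theta(\sigma)$ is a constant times the termwise expectation of this product at $\phi+\sigma$. Here $\phi$ is the Gaussian field on $\Wc$ with weight $e^{-\Dc/2}$.

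We will rewrite this product as a \emph{mixture}, that is, a countable convex combination, of other products. All Fourier coefficients will be nonnegative, which justifies the rearrangements.

A \emph{cluster} consists of a finite set $S\subseteq\Z^2$, a function $\rho$ supported in $S$, and a number $K>0$. It stands for the factor $1+K\mathsf c_\rho$. Its \emph{charge} is $\sum_y\rho(y)$, and $\len(S)$ is the length of a minimal spanning tree of $S$. Our products consist of combs of holes, of \emph{active} clusters, and of \emph{frozen} clusters. Each frozen cluster comes with a \emph{frozen square}.

A function $\zeta\in\Wc$ is \emph{admissible} for an active cluster at scale $\ell$ if
\begin{enumerate}[(i)]
\item it vanishes at distance more than $\ell/4$ from $S$;
\item it vanishes on every hole whose comb is still a factor;
\item it is constant on every frozen square.
\end{enumerate}
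The \emph{energy} and the \emph{weight} of the cluster are
\[
\mathcal E:=\max_{\zeta\text{ admissible}}\bigl(2\pi\langle\rho,\zeta\rangle-\tfrac12\Dc(\zeta)\bigr),\qquad W:=Ke^{-\mathcal E}(1+\|\rho\|_1)^2 .
\]
We choose a small absolute constant $\theta$, then $\ell_0$ large, then $\alpha:=c_0\Upsilon$ with a small $c_0$, and finally $\Upsilon$ large. A product is \emph{at stage $j$} if its combs are those of the holes of finite level at least $j$, its active clusters have mutual distances larger than $\ell_j$, and their weights at scale $\ell_j$ satisfy
\begin{equation}\label{IH}
W\le\ell_j^{-\alpha(1+\theta\len(S)/\ell_j)} .
\end{equation}
We also require that each frozen square has a level $i<j$, and that those of level $i$ have radius $\ell_i'$ and mutual distances at least $\ell_{i+1}$.

\emph{Step 2: Merging.} Suppose that the active clusters have disjoint sets $S_i$, and let $\ell\ge\ell_0$. We go through the balls $B(x,4\ell)$, $x\in4\ell\Z^2$, one at a time. At most $N:=(9\ell)^2$ active clusters meet such a ball. Their product equals
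\[
1+\sum_{s\ne0}\Bigl(\prod_{s_i\ne0}\frac{K_i}2\Bigr)\mathsf c_{\sum_is_i\rho_i},\qquad s_i\in\{0,\pm1\}.
\]
We have $\sum_{s\ne0}(4N)^{-\|s\|_1}<1$. The product is therefore a mixture of $1$ and of single clusters with $S=\bigcup_{s_i\ne0}S_i$, $\rho=\sum_is_i\rho_i$ and $K=\prod_{s_i\ne0}2NK_i$.

At the end, each ball meets at most one active cluster, so their mutual distances exceed $4\ell$. The set $S_i$ meets at most $C(1+\len(S_i)/\ell)$ balls. A final cluster that is composed of $n\ge1$ original ones thus obeys
\begin{equation}\label{merge}
K\le\prod_{i=1}^nK_i\,\ell^{\,C(1+\len(S_i)/\ell)},\qquad\len(S)\le\sum_{i=1}^n\len(S_i)+8\ell(n-1).
\end{equation}

\emph{Step 3: Stage $0$.} We write the comb of each site $y$ outside the holes as $\sum_{q\ge1}2^{-q}(1+2^{q+1}\mathsf c_{q1_y})$ and merge with $\ell=\ell_0$. A resulting cluster with $n$ sites has $n\le\|\rho\|_1$ and $K\le\ell_0^{C\|\rho\|_1}$. Multiples of $\rho$ are admissible and $\Dc(\rho)\le8\|\rho\|_2^2/\Upsilon$, whence $\mathcal E\ge2\Upsilon\|\rho\|_1$. It follows that $W\le e^{-\Upsilon n}$. Together with $\len(S)\le8\ell_0n$, this gives \eqref{IH} for $j=0$.

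\emph{Step 4: From stage $j$ to stage $j+1$, the clusters.} Let $\ell:=\ell_{j+1}$. We merge the active clusters with this $\ell$. The maximizers $\zeta_i$ of the constituents at scale $\ell_j$ are $\Dc$-orthogonal, and $\langle\rho_i,\zeta_{i'}\rangle=0$ for $i\ne i'$. The function $\sum_is_i\zeta_i$ thus shows that the energy of a merged cluster is at least the sum of the energies of its constituents. With $\Sigma:=\sum_i\len(S_i)$, we infer from \eqref{IH} and \eqref{merge} that
\begin{equation}\label{after}
W\le\ell_j^{-0.99\,\alpha(n+\theta\Sigma/\ell_j)}
\end{equation}
at scale $\ell_j$. We call the cluster \emph{small} if $n=1$ and $\Sigma\le2\ell_j/\theta$. If it is not small, then $0.99(n+\theta\Sigma/\ell_j)\ge\frac32\bigl(1.1+0.08(n-1)+\Sigma/(100\ell)\bigr)$, and hence
\begin{equation}\label{star}
W\le\ell^{-\alpha(1.1+\len(S)/(100\ell))}.
\end{equation}
For a small cluster with charge $q$ we pick $x\in S$ and distinguish three cases.
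\begin{enumerate}[(a)]
\item If $q=0$, we freeze the cluster. Its frozen square is $B(x,\ell_j')$ and has level $j$.
\item Suppose that $q\ne0$ and that $B(x,\ell_j')$ contains a point $y$ of a hole of level at least $j$. We replace $\rho$ by $\rho-q1_y$. This does not change the product, because either the comb of this hole is a factor or $y\in\mathcal H_\infty$. The energy is unchanged, and $W$ grows by at most a factor $4$. Then we freeze the cluster as in (a).
\item Otherwise we apply Lemma~\ref{cap} with $r=6\ell_j/\theta$ and $r'=\ell_j'$. The obstacles are the holes and the frozen squares of level less than $j$. The resulting $\zeta$ is admissible at scale $\ell$. It is $\Dc$-orthogonal to the maximizer at scale $\ell_j$, and $\langle\rho,\zeta\rangle=q$. The energy at scale $\ell$ is therefore larger by at least $2\pi^2q^2/\Dc(\zeta)\ge c\Upsilon\ln\ell_j$. For small $c_0$ this gives \eqref{star}.
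\end{enumerate}
A frozen cluster keeps the energy and the maximizer that it had at scale $\ell_j$. The new frozen squares have distance more than $3\ell$ from each other and from the remaining active clusters. All of the latter thus satisfy \eqref{star} at scale $\ell$.

\emph{Step 5: From stage $j$ to stage $j+1$, the holes.} We remove the combs of the holes of level $j$ one at a time. All weights now refer to the scale $\ell$. We will use that $1+\sum_iK_i\mathsf c_{\rho_i}$ is a mixture of single clusters of weight $W=\sum_iW_i$, with coefficients $W_i/W$.

Let $y$ be the base point of a hole of level $j$. We apply Lemma~\ref{cap} around $y$ with $r=10\ell_j'$ and $r'=\ell/4$, now including the obstacles of level $j$. Once the comb is removed, the resulting $\zeta$ is admissible for every cluster with $y\in S$. It satisfies $\zeta(y)=1$ and $\Dc(\zeta)\le C/(\Upsilon\ln\ell)$. The terms $2\mathsf c_{q1_y}$, $q\ge1$, with $S=\{y\}$ therefore have total weight at most $\ell^{-2\alpha}$.

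At most one of the clusters left active in Step~4 has distance at most $2\ell$ from $y$. If there is none, or if it has disappeared in the meantime, the comb becomes a mixture of clusters with $S=\{y\}$ that satisfy \eqref{IH} for $j+1$. Otherwise let $(S,\rho,K)$ be the present form of that cluster and $W$ its weight. Its product with the comb is
\[
\frac12\Bigl(1+\sum_{q\ge1}4\,\mathsf c_{q1_y}\Bigr)+\frac12\Bigl(1+\sum_{q\in\Z}2K\,\mathsf c_{\rho+q1_y}\Bigr).
\]
The first bracket is treated as before. In the second we use the set $S\cup\{y\}$. Let $\zeta_*$ minimize $\Dc$ among its admissible functions with value $1$ at $y$. Truncation shows that $0\le\zeta_*\le1$, and $\Dc(\zeta_*)\le\Dc(\zeta)\le1$. Moreover, $\zeta_*$ is $\Dc$-orthogonal to the previous maximizer of $\rho$, since the latter vanishes at $y$. The energy of $\rho+q1_y$ thus exceeds that of $\rho$ by at least $2\pi^2(q+\langle\rho,\zeta_*\rangle)^2$. Since $|\langle\rho,\zeta_*\rangle|\le\|\rho\|_1$, the total weight of the second bracket is at most $CW$.

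A cluster from Step~4 acquires at most $C(1+\len(S)/\ell)$ base points. Each adds at most $2\ell$ to its length and multiplies its weight by at most $C$. For small $\theta$ and large $\alpha$, the bound \eqref{star} therefore implies \eqref{IH} for $j+1$. The mutual distances of the active clusters exceed $\ell$. Hence we have a mixture of products at stage $j+1$.

\emph{Step 6: Conclusion.} For large $j$ no combs are left, and there is at most one active cluster. It is small and is frozen by (a) or (b). It thus suffices to prove the proposition for a product of frozen clusters in place of the product of combs.

Let $\rho$ and $\rho'$ be two distinct frozen clusters of levels $j\le j'$, with maximizers $\zeta$ and $\zeta'$. The support of $\rho'$ lies in the holes of level at least $j$ and in the other clusters that were active at stage $j$. Hence $\langle\rho',\zeta\rangle=0$. If $j<j'$, then $\zeta'$ is constant on the frozen square of $\rho$. This square contains the support of $\rho$ and a neighborhood of that of $\zeta$, and $\rho$ has charge zero. Hence $\langle\rho,\zeta'\rangle=0$, and $\zeta$ and $\zeta'$ are $\Dc$-orthogonal. For $j=j'$ the same holds by symmetry and because the squares are disjoint.

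We may therefore integrate out the component of $\phi$ along each maximizer separately. With $\phi^\perp$ the remaining part of $\phi$, the expectation of the product becomes
\[
\E\prod_\rho\bigl(1+z_\rho\cos(X_\rho+Y_\rho)\bigr),\qquad z_\rho:=Ke^{-\mathcal E},\quad X_\rho:=2\pi\langle\rho,\phi^\perp\rangle,\quad Y_\rho:=2\pi\langle\rho,\sigma\rangle .
\]
By \eqref{after}, we have $z_\rho(1+\|\rho\|_1)^2\le4\ell_j^{-0.99\alpha}\le\frac12$ on level $j$. Weighting with the product at $\sigma=0$ thus defines a probability measure, and it is even in $\phi^\perp$. The function $\ln(1+z_\rho\cos(\cdot))$ is even and periodic, and its second derivative is bounded by $Cz_\rho$. By Jensen's inequality, the ratio of the expectations at $\sigma$ and at $0$ is at least
\[
\exp\Bigl(-C\sum_\rho z_\rho\dist(\langle\rho,\sigma\rangle,\Z)^2\Bigr).
\]
Since $\rho$ is integer-valued and has charge zero, $\dist(\langle\rho,\sigma\rangle,\Z)^2\le2\ell_j'\|\rho\|_1^2\sum_e\dist(\nabla_e\sigma,\Z)^2$, where $e$ runs over the edges of its frozen square. The squares of one level are disjoint, and $C\sum_j\ell_j^{5/4-0.99\alpha}\le1/(4\Upsilon)$ for large $\Upsilon$. This proves the claim.
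\end{proof}

\subsection{Two consequences}

From now on $\Upsilon$ is as large as Proposition~\ref{FS} requires.

\begin{cor}\label{char}
Suppose that $\sum_zD(z)^2\le m_1^2$. Let $f\colon\Sq\to\R$ have constant sign with $f_0/4\le|f|\le f_0$, and assume that $V:=\Upsilon f_0^2m_1^4$ is small. If $\psi\in\Wc_\Z$ has the weight $e^{-\Dc(\psi)/2}$, then $|\E\,e^{i\langle f,\psi\rangle}|\le e^{-cV}$.
\end{cor}

\begin{proof}
Let $\sigma_f\in\Wc$ represent $\langle f,\cdot\rangle$ in the scalar product defined by $\Dc$. Then
\[
\E\,e^{s\langle f,\psi\rangle}=e^{s^2\Dc(\sigma_f)/2}\,\Theta(-s\sigma_f)/\Theta(0),\qquad s\in\R .
\]
Poisson summation gives $\Theta\le\Theta(0)$. Together with Proposition~\ref{FS}, this shows that the right side lies between $e^{s^2\Dc(\sigma_f)/4}$ and $e^{s^2\Dc(\sigma_f)/2}$.

We have $\Dc(\sigma_f)=\sup_{\sigma\in\Wc}\langle f,\sigma\rangle^2/\Dc(\sigma)$. This is at most $CV$ by the Poincar\'e inequality in $\Sq$. The function $\sigma(z):=\dist(\hat z,\Sq^{\mathrm c})$ belongs to $\Wc$ and satisfies $\sum_z\sigma(z)\ge cm_1^3-m_1^2$ and $\Dc(\sigma)\le Cm_1^2/\Upsilon$. Hence $\Dc(\sigma_f)\ge cV$. The symmetric variable $\langle f,\psi\rangle$ thus has variance between $cV$ and $CV$ and fourth moment at most $CV^2$. A Taylor expansion of the cosine proves the claim.
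\end{proof}

Rotation by $90^\circ$ identifies antisymmetric functions on the edges of $\Z^2$ with flows on the dual lattice. The gradients of functions in $\Wc$ then become divergence-free flows in the planar square with plaquettes $\Sq$. They vanish on every edge whose two adjacent plaquettes lie in the same hole. We call such edges \emph{closed}. In the application, all bad edges are closed.

\begin{cor}\label{two}
Let $\Bc$ satisfy the hypothesis of Lemma~\ref{Gacs} with $N=1$ and small $\varepsilon$. Let $x\ne y$ be sites of the dual lattice at distance at least $m_1/5$ from $\Sq^{\mathrm c}$. With probability at least $\frac12$ there is an integer unit flow $n_{xy}$ from $x$ to $y$ that vanishes on all closed edges and satisfies
\[
\sum_{\psi\in\Wc_\Z}e^{-\|\nabla\psi+n_{xy}\|_2^2/(2\Upsilon)}\ge(2+|x-y|)^{-C/\Upsilon}\,\Theta(0).
\]
\end{cor}

\begin{proof}
The function $(\arg(z-x)-\arg(z-y))/(2\pi)$ has a real branch off the segment from $x$ to $y$ that vanishes at infinity. We multiply it by a smooth cutoff that equals $1$ at distance more than $m_1/6$ from $\Sq^{\mathrm c}$ and vanishes within $m_1/10$ of $\Sq^{\mathrm c}$. This gives a smooth map $\vartheta\colon\R^2\setminus\{x,y\}\to\R/\Z$ with
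\[
|d\vartheta(z)|\le C\,\Psi(z),\qquad\Psi(z):=\frac{|x-y|}{|z-x|\,|z-y|},\qquad\sum_{z\in\Z^2}\Psi(z)^2\le C\ln(2+|x-y|).
\]
By Lemma~\ref{Gacs}, Markov's inequality and a union bound, the following two properties hold together with probability at least $\frac12$:
\[
D(z)\le\frac{\dist(z,\{x,y\})}{100}\ \text{ for all }z,\qquad\sum_z(1+D(z)^2)\,\Psi(z)^2\le C\ln(2+|x-y|).
\]
On this event we define $v(z,z')$, for neighbors $z,z'$, as the integral of $d\vartheta$ along the segment from $\hat z$ to $\hat z'$. By the first property, $v$ differs by a gradient from the integral from $z$ to $z'$. Hence $v$ is a unit flow between $x$ and $y$, which we orient from $x$ to $y$ by changing the sign of $\vartheta$ if necessary. It vanishes on closed edges, and $\|v\|_2^2\le C\ln(2+|x-y|)$. If $\sigma\in\Wc$ is a real lift of $z\mapsto\vartheta(\hat z)$, then $n_{xy}:=v-\nabla\sigma$ is an integer unit flow that vanishes on closed edges.

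Let $\sigma_1\in\Wc$ be such that $v_1:=n_{xy}-\nabla\sigma_1$ is orthogonal to $\nabla\Wc$. Then $\|v_1\|_2\le\|v\|_2$, and the sum in question equals $e^{-\|v_1\|_2^2/(2\Upsilon)}\Theta(\sigma_1)$. Since $\dist(\nabla_e\sigma_1,\Z)\le|v_1(e)|$, Proposition~\ref{FS} proves the claim.
\end{proof}

\section{Proof of the Main Results}\label{S6}

We fix $\varepsilon$ so small that Corollary~\ref{two} applies and that $\varepsilon'\le\frac12$ in Lemma~\ref{Gacs}. Let $\Upsilon=c_\varepsilon R^d$ be given by Proposition~\ref{Peierls}, and let $R$ be large.

\subsection{Proof of Theorem~\ref{T1}}

We have $|A|\le|a|$, $|\nabla A|\le|k||a|$ and $\|A\|^2=|a|^2L^d/2$. Since $L\ge2\pi/|k|$, the number $m$ is large. We estimate the two products in \eqref{RepZ} separately.

\begin{lem}\label{cost}
We have $\displaystyle\E\prod_{\mathrm{vertices}}\frac{|w(A)|^2}{w(0)^2}\le\exp\bigl(C\beta\,(g^{-1}+R^4|k|^2)\,\|A\|^2\bigr)$.
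\end{lem}

\begin{proof}
We bound each factor by $1+(|w(A)|^2/w(0)^2-1)_+$, multiply out and apply Lemma~\ref{Ruelle}. It then suffices to show, for each $\tau$, that
\[
\sum_{\mathrm{labels}}\frac{(|w(A)|^2-w(0)^2)_+}{w(0)}\le C(g^{-1}+R^4|k|^2)\,|a|^2L^d .
\]
Mixed vertices and carriers do not contribute. By \eqref{U} we have $|\varphi_p|\le C|a|e^{-|u-v|}$ and $|\Rea\varphi_p|\le C|a|^2e^{-|u-v|}$. A shift vertex thus contributes at most $|\Rea\varphi_p|+|\varphi_p|^2/\nu_p\le Cg^{-1}|a|^2e^{-|u-v|}$.

The rate of a plain vertex has the form $\sum_iw_ie^{i\xi_i}$ with real $w_i$ and $\sum_i|w_i|\le Cw(0)$. Therefore,
\[
|w(A)|^2-w(0)^2=-\sum_{i,j}w_iw_j\bigl(1-\cos(\xi_i-\xi_j)\bigr)\le Cw(0)\sum_i|w_i|\,(\xi_i-2A_p)^2 .
\]
The phases $\xi_i$ are $2A_s$, $0$ and $2A_{p,\gamma}$. They obey
\begin{gather*}
|A_s-A_p|\le C|a|\,|p-s|\,(1+|k||u-v|),\qquad|A_p|\le|a||u-v|,\\
|A_{p,\gamma}-A_p|\le C|k||a|M^2(1+|\gamma|)^2,
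\end{gather*}
where the last bound is Stokes' theorem. By \eqref{U} and $|k|R\le1$, the first two kinds contribute at most $C|a|^2L^d$ after summation over $p$. Since $2d\kappa<1$, the third kind contributes at most $Cm^dM^{2d}R^{-d}\,|k|^2|a|^2M^4\le CR^4|k|^2|a|^2L^d$.
\end{proof}

\begin{lem}\label{gain}
For each window we have $\displaystyle\E\Bigl|\frac{\Pi_A}{\Pi_0}\Bigr|^{2\beta/\delta}\le\exp\bigl(-\beta\,(cR^2-CR^4|k|^2)\,\|A\|^2\bigr)$.
\end{lem}

\begin{proof}
\emph{Step 1.} We start with the determinants in \eqref{PiA}. The sum of $\xi$ along a closed walk of length $n$ in $\T$ is at most $C|k||a|M^2n^2$ in absolute value. For contractible walks this is Stokes' theorem. For the others it follows from the trivial bound $2|a|Mn$ and $n\ge m\ge2\pi/(M|k|)$. Expanding the logarithms of the determinants into closed walks, we see that their ratio is at most $\exp(Cm^dM^4|k|^2|a|^2)\le\exp(CR^4|k|^2\|A\|^2)$.

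\emph{Step 2.} Since $k\cdot a=0$, we may relabel the coordinates such that $|k_1a_2-k_2a_1|\ge|k||a|/d$. Let $f(x)$ be the circulation of $\xi$ around the $(1,2)$-plaquette at $x\in\T$. It has the form
\[
f(x)=f_0\cos(Mk\cdot x+\theta_0),\qquad cM^2|k||a|\le f_0\le CM^2|k||a| .
\]
The mean of $f^2$ over $\T$ is $f_0^2/2$, so $|f|\ge f_0/2$ on at least a third of the sites. Let $m_1:=\lfloor1/(10M|k|)\rfloor$. This number is large, and $m\ge60m_1$. We pack each $(1,2)$-plane with disjoint squares of $m_1^2$ sites. At least $m^d/(4m_1^2)$ of them contain a site with $|f|\ge f_0/2$, and we keep only these. On each of them $f$ has constant sign and $f_0/4\le|f|\le f_0$. The number $V=\Upsilon f_0^2m_1^4$ is comparable to $R^d|a|^2/|k|^2$. By \eqref{weak}, both $V$ and $\beta V$ are small.

\emph{Step 3.} In each square we form the holes of the set of its bad plaquettes. Let $\Lb'$ be the direct sum of the lattices $\nabla\Wc_\Z$ over all squares, and let
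\begin{equation}\label{Dprime}
\Dc'(n):=\sum_e\max\{t_e,1/\Upsilon\}\,n_e^2 .
\end{equation}
For flows that vanish on the bad edges, $\Dc'(n)=\|n\|_2^2/\Upsilon$. Lemma~\ref{RSD} thus bounds $|\Theta_t(n_*,\xi)|/\Theta_t(n_*)$ by the product over the squares of the characteristic functions in Corollary~\ref{char}.

We call a square \emph{irregular} if $\sum_zD(z)^2>m_1^2$. The factor of an irregular square is at most $1$, and that of any other square is at most $e^{-cV}$. By Proposition~\ref{Peierls}, Lemma~\ref{Gacs} and Markov's inequality, any $N$ given squares are all irregular with probability at most $2^{-N}$. With $s:=e^{-2cV\beta/\delta}$ we conclude that
\[
\E\Bigl|\frac{\Theta_t(n_*,\xi)}{\Theta_t(n_*)}\Bigr|^{2\beta/\delta}\le\E\prod_{\mathrm{squares}}\bigl(s+(1-s)1_{\mathrm{irregular}}\bigr)\le\Bigl(\frac{1+s}2\Bigr)^{m^d/(4m_1^2)}\le e^{-c\beta Vm^d/m_1^2}.
\]
The last step uses that $\beta V$ is bounded. Finally, $Vm^d/m_1^2\ge cR^dM^2m^d|a|^2\ge cR^2\|A\|^2$. The claim follows from \eqref{PiA}, Step~1 and Jensen's inequality.
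\end{proof}

There are $\beta/\delta$ windows, and all have the same law. We apply H\"older's inequality to \eqref{RepZ} and insert Lemmas~\ref{cost} and~\ref{gain}. This gives
\[
F(A)-F(0)\ge\bigl(cR^2-Cg^{-1}-CR^4|k|^2\bigr)\|A\|^2 .
\]
If $gR^2$ is large and $R|k|$ is small, this is the lower bound in \eqref{main}.

For the upper bound we use $F(A)-F(0)\le\langle H(A)-H\rangle$. The Gibbs state of $H$ is a real matrix, so only the real parts of the phases contribute. The right side is therefore at most $C\sum_p(|h_p|+J_p)A_p^2\le CR^2\|A\|^2$. This proves Theorem~\ref{T1}.\qed

\subsection{Proof of Corollary~\ref{Meissner}}

The function $F$ is smooth on the finite-dimensional space $\mathcal A_L$, and complex conjugation shows that it is even. Its Hessian $\mathsf K$ at $0$ commutes with the lattice translations. The wave vectors in $\mathcal A_L$ are distinct modulo $2\pi\Z^d$, so $\mathsf K$ acts on each Fourier coefficient by a Hermitian matrix $\mathsf K(k)$ on $k^\perp$. Theorem~\ref{T1} gives $\mathsf K(k)\ge2cR^2$. The first claim now follows from the implicit function theorem. The derivative $A':=\partial_\varepsilon A_\varepsilon|_{\varepsilon=0}$ solves
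\[
\bigl(\mu_0\mathsf K(k)+|k|^2\bigr)\widehat{A'}(k)=\widehat{\curl^*H_{\mathrm{ext}}}(k)
\]
for the wave vectors in $\mathcal A_L$. The right side is bounded by $|k||\widehat H_{\mathrm{ext}}(k)|$, and $|\widehat B(k)|=|k||\widehat{A'}(k)|$. This proves the second claim.\qed

\subsection{Proof of Theorem~\ref{T2}}

Let $d=2$ and $A=0$. The following lemma allows us to pass from block averages to pointwise bounds.

\begin{lem}\label{Harnack}
For distinct sites $u,u',v\in\Lambda$ we have $G(u'-v)\ge c\,J(u-u')\,G(u-v)^2$.
\end{lem}

\begin{proof}
Let $O:=b_{u'}^*b_v$, $O':=b_u^*b_{u'}$ and $s:=J(u-u')$. For $0\le\tau\le\delta_0$ we have $e^{-\tau(H+sO')}\in\Cc$, and hence $\Tr[e^{-(\beta-\tau)H}e^{-\tau(H+sO')}O]\ge0$. We expand in $sO'$ and use \eqref{Holder} and $\|[H,O']\|\le C$. This gives $\langle O\rangle\ge s\tau\langle O'O\rangle-Cs\tau^2$. If $O$ is placed on the other side of the exponential, we get the same bound with $OO'$.

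With $n':=c_{u'}^*c_{u'}$ and $E:=c_u^*c_v$ we have
\[
O'O+OO'=((1-n')E)^{\otimes2}+(n'E)^{\otimes2}=\tfrac12E^{\otimes2}+\tfrac12((1-2n')E)^{\otimes2}.
\]
The last term lies in $\Cc$. Thus $2G(u'-v)\ge s\tau\bigl(\frac12G(u-v)-C\tau\bigr)$, and we choose $\tau=cG(u-v)$.
\end{proof}

\emph{The lower bound.} Let $x\ne y$ be sites of $\T$. We cut $\T$ open to a square with $m_1=m$ in such a way that $x$ and $y$ keep their distance and lie at least $m/5$ from the boundary. We apply Lemma~\ref{RSD} with $\Lb'=\nabla\Wc_\Z$ and the form \eqref{Dprime}. By Proposition~\ref{Peierls} and Corollary~\ref{two}, we have with probability at least $\frac12$
\begin{equation}\label{sym}
\Theta_t(n_*+n_{xy})+\Theta_t(n_*-n_{xy})\ge2\,(2+|x-y|)^{-C/\Upsilon}\,\Theta_t(n_*).
\end{equation}
By Proposition~\ref{many}, the four numbers $N_x^\pm,N_y^\pm$ are positive with probability at least $\frac78$. Expanding a permanent along one row and one column, we also find
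\begin{align*}
\E[r_x^2\,|\,\omega]&=\frac{\Pi_0(N^++1_x,N^-+1_x)}{\Pi_0(N^+,N^-)}\\
&=\mathsf C_0(x,x)+\sum_{x',y'}\mathsf C_0(x',x)\,\mathsf C_0(x,y')\,N_{x'}^+N_{y'}^-\,\frac{\Pi_0(N^+-1_{x'},N^--1_{y'})}{\Pi_0(N^+,N^-)} .
\end{align*}
By \eqref{RepG} and $G\le1$, this gives $\E\,r_x^2\le CR^2$. Hence $r_xr_y\le CR^2$ with probability at least $\frac78$.

All three events occur together with probability at least $\frac14$. We add \eqref{RepG} for $(x,y)$ and for $(y,x)$, and insert \eqref{Pixy} and \eqref{sym}. It follows that there are $u\in Q_x$ and $v\in Q_y$ with
\[
G(u-v)\ge c_R\,(2+|x-y|)^{-C/R^2}.
\]
Given $z\ne0$, we choose $x\ne y$ such that $Q_x-Q_y$ lies within distance $CR$ of $z$. If $u-v\ne z$, we apply Lemma~\ref{Harnack} with $u'=v+z$. In either case we obtain the lower bound in \eqref{BKT}. For $z=0$ it follows from $G(0)\ge G(z)$, which is the Cauchy--Schwarz inequality.

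\emph{The upper bound.} This part follows \cite{MS77,KT92}. For a real function $\phi$ on $\Lambda$ let $S:=\exp\sum_{u,\sigma}\phi_uc_{u\sigma}^*c_{u\sigma}$. The inequality of Koma and Tasaki states that
\[
|\langle X\rangle|\le\|SXS^{-1}\|\exp\bigl(\beta\,\|\tfrac12(SHS^{-1}+S^{-1}HS)-H\|\bigr).
\]
We take $X=b_z^*b_0$ and $\phi_u:=s\bigl(\ln\frac{1+|z|}{1+|u|}\bigr)_+$ with $0<s\le1/(4R)$. Then $|\phi_{u+w}-\phi_u|\le s|w|$ and $\sum_u(\phi_{u+w}-\phi_u)^2\le Cs^2|w|^2\ln(2+|z|)$. The norm in the exponent is therefore at most
\[
C\sum_p(|h_p|+J_p)\bigl(\cosh(2\phi_u-2\phi_v)-1\bigr)\le CR^2s^2\ln(2+|z|),
\]
while $\|SXS^{-1}\|\le(1+|z|)^{-2s}$. The choice $s=cT/R^2$ gives the upper bound in \eqref{BKT} and completes the proof of Theorem~\ref{T2}.\qed

\end{document}
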